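\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\Pic}{\on{Pic}}
\newcommand{\NS}{\on{NS}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\rk}{\on{rk}}
\newcommand{\ch}{\on{ch}}
\newcommand{\pr}{\on{pr}}
\newcommand{\dR}{\det R\Gamma}
\newcommand{\cEnd}{\mathcal{E}nd}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
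\newcommand{\oP}{\overline{\mathcal{P}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\isoto}{\xrightarrow{\ \sim\ }}

\title[Autoduality of Beauville--Mukai systems]{Autoduality of Beauville--Mukai systems via hyperholomorphic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the Fourier--Mukai autoduality of compactified Jacobians over the whole of a very ample linear system on a K3 surface, non-reduced curves included, by identifying the Fourier transforms of ample line bundles with hyperholomorphic bundles. For primitive Mukai vectors and generic stability conditions, this proves the duality of Beauville--Mukai systems predicted by Toda's Dolbeault geometric Langlands-type conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a complex K3 surface and $\beta$ a very ample class with $\beta^2=2g-2$. A moduli space $M$ of stable one-dimensional sheaves with primitive Mukai vector $(0,\beta,\chi)$ is a hyperk\"ahler manifold, and taking supports gives a Lagrangian fibration
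\[
\pi\colon M\longrightarrow B=|\beta|\cong\bP^g,
\]
the \textit{Beauville--Mukai system}. Its general fibre is a Jacobian, hence self-dual. If $M'$ is a second such space, with Euler characteristic $\chi'$, one therefore expects the Poincar\'e bundle of the smooth fibres to extend to $M\times_BM'$ and to give a $B$-linear equivalence
\begin{equation}\label{eq:dual}
\Db(M',\alpha'^{-e})\isoto\Db(M,\alpha^{e'}).
\end{equation}
Here $\alpha,\alpha'$ are the Brauer classes obstructing universal sheaves, and $e=\chi+g-1$, $e'=\chi'+g-1$ are the degrees. This is the duality of quasi-BPS categories in Toda's Dolbeault geometric Langlands-type conjecture \cite[Conjecture 1.3]{Toda}, for a K3 surface and in the absence of strictly semistable sheaves; see also \cite{PT}.

Arinkin \cite{Ari} constructed the kernel over the locus $B^\circ$ of integral curves. This settles \eqref{eq:dual} when $B^\circ=B$, as shown by Addington, Donovan and Meachan \cite{ADM}. Melo, Rapagnetta and Viviani \cite{MRV} extended the construction to reduced curves. It uses the Hilbert scheme of points of the curve as a chart, and so it only reaches sheaves that are generically invertible. However, if $\beta$ is $r$ times the class of a smooth curve $C$, then the fibre of $\pi$ over $rC$ has an entire component consisting of rank $r$ vector bundles on $C$. For the analogous Hitchin system, there are results on non-reduced curves in rank two, by Li \cite{Li} and in work announced in \cite{Toda}.

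A different source of derived equivalences is Verbitsky's theory of hyperholomorphic bundles \cite{Ver96}, as developed by Markman \cite{Mar20,Mar24}. It yields many equivalences between manifolds of $K3^{[g]}$-type \cite{KK,MSYZ,Zhang}. These are built from kernels that are vector bundles on the full product, and the construction does not keep track of the fibration. Closer to our purpose, Bai \cite{Bai} recovered Arinkin's sheaf by deforming a kernel on the Hilbert scheme of an elliptic surface.

The main result (Theorem~\ref{thm:main}) establishes \eqref{eq:dual} over all of $B$, with no condition on the Picard group of $S$ or on the divisibility of $\beta$.

\begin{thmintro}
Let $M$ and $M'$ be taken with respect to generic stability conditions. The direct image $\oP$ of Arinkin's sheaf to $M\times_BM'$ is flat over both factors, and it induces an equivalence \eqref{eq:dual}.
\end{thmintro}

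We never describe $\oP$ over a non-reduced curve. Flatness over $M$ amounts to saying that the transforms $W_k$ of sufficiently ample line bundles on $M'$, which are vector bundles over $B^\circ$, extend to vector bundles on $M$. We produce the extensions by transporting O'Grady's rigid bundles \cite{OG24} from a Hilbert scheme to $M$ along twistor lines (\S\ref{sec:hyper}). The idea of recognizing these bundles from their restrictions to Lagrangian fibres is due to O'Grady \cite{OG22,OG24}.

After stating two corollaries in \S\ref{sec:main}, we define the bundles $W_k$ in \S\ref{sec:W}. In \S\ref{sec:ext} we prove the main theorem, using Proposition~\ref{prop:main} from the end of the paper. Arinkin's dimension estimate just fails to give full faithfulness here, and a Riemann--Roch computation closes the gap. The last two subsections prove Proposition~\ref{prop:main}. We show that $W_k$ is stable on one-nodal fibres and compute its discriminant over a pencil (\S\ref{sec:nodal}). Since Langton's algorithm strictly lowers the discriminant, and the answer agrees with O'Grady's formula, the two bundles coincide (\S\ref{sec:comp}). Thus the behaviour of $\oP$ over the worst curves is forced by a calculation at a single node.

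\section{Preliminaries}

We work over $\mathbb{C}$. For a sheaf $E$ of positive rank, put
\[
\Delta(E)=c_1(E)^2-2\rk(E)\ch_2(E),\qquad \kappa(E)=\ch(E)\exp(-c_1(E)/\rk E).
\]
For a vector bundle, $\Delta(E)=-\ch_2(\cEnd E)$, and both classes depend only on $\bP(E)$. Stability of torsion-free sheaves always means slope stability.

\subsection{Beauville--Mukai systems}\label{sec:BM}
Call $D\in\NS(S)_\bQ$ a \textit{generic parameter} if $\chi=D\cdot\beta$ is an integer, while $D\cdot\beta_1\notin\bZ$ whenever $\beta=\beta_1+\beta_2$ with $\beta_1,\beta_2$ effective and nonzero. Then $\chi$ is prime to the divisibility $r$ of $\beta$ in $H^2(S,\bZ)$. A pure sheaf $G$ with Mukai vector $(0,\beta,\chi)$ is \textit{$D$-stable} if $\chi(G_1)<D\cdot c_1(G_1)$ for all $0\ne G_1\subsetneq G$. After tensoring with an ample line bundle, this is Gieseker stability for a generic polarization.

The stack $\cM$ of $D$-stable sheaves is a $\Gm$-gerbe, with Brauer class $\alpha$, over a projective hyperk\"ahler manifold $M$ of $K3^{[g]}$-type \cite{Yos}. We identify $\alpha^w$-twisted sheaves with sheaves of weight $w$ on $\cM$. The map $\pi\colon M\to B$ is a Lagrangian fibration, hence flat \cite{Mat}. We write $M_C$ for the fibre over $C$, $M^\circ=\pi^{-1}(B^\circ)$, and $M_K$ for the fibre over the function field $K$ of $B$. A prime refers to a second generic parameter $D'$.

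Let $q$ be the Beauville--Bogomolov form and $f=\pi^*c_1(\cO(1))$. On a smooth fibre, the image of $H^2(M,\bQ)$ is spanned by the theta class $\theta$. The Fujiki relation $\int\lambda^gf^g=g!\,q(\lambda,f)^g$ shows that $\lambda$ restricts to $q(\lambda,f)\theta$.

Since $\beta$ is very ample, we have $g\ge3$, and the singular members of a general pencil have a single node. They are irreducible, because members of $|\beta|$ are $2$-connected \cite{SD}. Hence
\begin{equation}\label{eq:codim}
\on{codim}(B\setminus B^\circ)\ge2.
\end{equation}
The fibres over $B^\circ$ are integral, so $\Pic(M_K)=\Pic(M)/\bZ f$. Likewise, as the universal curve is a projective bundle over $S$, the generic curve has $\Pic(C_K)=\Pic(S)$.

\subsection{Arinkin's sheaf}\label{sec:Ari}
If one of the sheaves $G,F$ on a curve $C\in B$ is invertible, set
\begin{equation}\label{eq:P}
\cP(G,F)=\dR(G\otimes F)\otimes\dR(\cO_C)\otimes\dR(G)^{-1}\otimes\dR(F)^{-1}.
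\end{equation}

\begin{thm}[\cite{Ari}; see \cite{ADM} for the twists]\label{thm:Ari}
Over $B^\circ$, the line bundle \eqref{eq:P} extends to a maximal Cohen--Macaulay sheaf $\cP$ of weights $(e',e)$ on $\cM^\circ\times_{B^\circ}\cM'^\circ$. It is flat over both factors and induces an equivalence $\Db(M'^\circ,\alpha'^{-e})\simeq\Db(M^\circ,\alpha^{e'})$.
\end{thm}

The sheaf $\cP$ is symmetric in $G$ and $F$. For a family of line bundles $y$, it satisfies
\begin{equation}\label{eq:mult}
\cP(G\otimes y,F)\cong\cP(G,F)\otimes\cP(y,F).
\end{equation}
We write $\cP_G=\cP(G,-)$. By \eqref{eq:codim}, the direct image $\oP$ of $\cP$ to $\cM\times_B\cM'$ is a reflexive coherent sheaf, and \eqref{eq:mult} remains valid for it.

Suppose now that $C$ is integral with a single node $c$. We recall the standard description of $M_C$ \cite{AK}. The group $\Pic^0(C)$ is an extension of the Jacobian $A$ of the normalization by $\Gm$. The normalization $\nu\colon\Pi\to M_C$ is a $\bP^1$-bundle $\rho\colon\Pi\to A$, on whose fibres $\Gm$ acts in the standard way. The two fixed sections $A_0,A_\infty$ are glued to form the singular locus, which we identify with $A$. Numerically,
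\[
A_0\equiv A_\infty,\qquad A_0^2\equiv0,\qquad K_\Pi\equiv-2A_0,\qquad\nu^*\theta\equiv A_0+\rho^*\theta_A.
\]
Let $G$ be non-invertible. By the construction in \cite[\S 4.1]{Ari}, applied to the length one subscheme $c$, the sheaf $\cP_G$ is the restriction of the universal sheaf to $\{c\}\times M'_C$, up to a line bundle $\cP_y$. In the notation for $M'_C$, this gives
\begin{equation}\label{eq:PG}
\cP_G\cong\nu'_*N_G,\qquad N_G\in\Pic(\Pi'),\quad N_G\equiv-A'_0.
\end{equation}

\subsection{Semi-homogeneous bundles}\label{sec:semi}
Let $(J,\theta)$ be a principally polarized abelian variety of dimension $n$, and $L$ a line bundle of class $k\theta$ with $k>0$. We use the following facts.
\begin{enumerate}[wide, labelindent=0pt, label=(\alph*)]
\item The Fourier transform $\widehat L$ is a stable semi-homogeneous bundle of rank $k^n$ with $c_1/\rk=-\theta/k$. Its pullback along the isogeny $\phi_L=[\pm k]$ is $H^0(L)\otimes L^{-1}$ \cite{Muk78,Muk81}.
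\item A semistable bundle with $\Delta=0$ is an iterated extension of simple semi-homogeneous bundles with the same $c_1/\rk$ \cite{MN,Muk78}.
\item A simple semi-homogeneous bundle with $c_1/\rk=-\theta/k$ is of the form $\widehat L\otimes P_z$ with $P_z\in\Pic^0(J)$, and $\widehat L\otimes P_z\cong\widehat L$ if and only if $kz=0$ \cite[\S 7]{Muk78}.
\end{enumerate}

\subsection{Hyperholomorphic bundles}\label{sec:hyper}
Fix an elliptic K3 surface $S_0$ with a section and integral fibres, and put $Y=S_0^{[g]}$. The relative Fourier transform of $k$ times the section is a spherical bundle $F_k$ of rank $k$, stable on the smooth fibres. For a vector bundle $F$ on $S_0$, let $F[g]$ be the image of $F^{\boxtimes g}$ under the Bridgeland--King--Reid--Haiman equivalence $\Db([S_0^g/\mathfrak S_g])\simeq\Db(Y)$. We write $H^2(Y,\bZ)=H^2(S_0,\bZ)\oplus\bZ\delta$ as usual.

\begin{thm}[\cite{OG24}]\label{thm:OG}
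The object $F_k[g]$ is a vector bundle of rank $k^g$, with
\[
c_1=k^{g-1}\Big(c_1(F_k)-\frac{k-1}2\,\delta\Big),\qquad\Delta=\frac{k^{2g-2}(k^2-1)}{12}\,c_2(Y).
\]
\end{thm}

The deformation argument in the next proof follows \cite{Ver96,Mar20}, and the last step follows \cite{OG22}.

\begin{prop}\label{prop:E}
Let $k$ be a prime not dividing $2g-2$, and let $b\in\NS(M)$ satisfy $k\nmid q(b,f)$. There is a vector bundle $E$ of rank $k^g$ on $M$ such that
\begin{enumerate}[label=(\roman*)]
\item $c_1(E)\in k^{g-1}b+\bZ f$;
\item $\Delta(E)=\frac1{12}k^{2g-2}(k^2-1)\,c_2(M)$;
\item $\kappa(E)$ is a parallel transport of $\kappa(F_k[g])$;
\item $E$ is semistable on the generic fibre of $\pi$.
\end{enumerate}
\end{prop}

\begin{proof}
For a subsheaf $N$ of intermediate rank in a bundle $E$, put
\[
\xi_N=\rk(E)c_1(N)-\rk(N)c_1(E).
\]
By the Fujiki relations, the difference of the slopes of $N$ and $E$ has the sign of $q(\xi_N,\omega)$ for a K\"ahler class $\omega$. On the generic fibre of a Lagrangian fibration with isotropic class $f$, it has the sign of $q(\xi_N,f)$.

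\textit{The starting point.} On a general fibre of $Y\to\bP^g$, the bundle $F_k[g]$ is an external product of stable bundles, hence stable. So $q(\xi_N,f_Y)\le-1$ for all $N$. For a real ample class $h$, the numbers $q(\xi_N,h)$ are bounded above. Thus $F_k[g]$ is stable for $\omega_Y=f_Y+\epsilon h$ with $\epsilon>0$ small. We take $\omega_Y$ very general of this form, so that its twistor line contains manifolds with trivial Picard group.

\textit{The marking.} Let $b_0=c_1(F_k)-\frac{k-1}2\delta$, an integral class which is nonzero modulo $k$. Since $q(b+tf)=q(b)+2t\,q(b,f)$, we may add a multiple of $f$ to $b$ and assume $q(b)\equiv q(b_0)\bmod k$. The monodromy group of $Y$ contains all Eichler transvections \cite[\S 9]{Mar11}. The form $q$ is nondegenerate modulo the odd prime $k$, and the reductions of these transvections generate a group which is transitive on the nonzero vectors of each norm. Hence some parallel transport $\tau\colon H^2(Y,\bZ)\to H^2(M,\bZ)$ satisfies $\tau(b_0)\equiv b\bmod k$.

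\textit{The deformation.} Let $\omega$ be a very general real ample class on $M$. There is a chain of twistor lines realizing $\tau$ which begins with that of $(Y,\omega_Y)$, ends with that of $(M,\omega)$, and whose consecutive lines meet at manifolds with trivial Picard group \cite{Ver13,Huy}.

Suppose an Azumaya algebra $\cA$ is polystable as a vector bundle, and that $c_2(\cA)$ is a multiple of the second Chern class of the manifold. Its Hermite--Einstein connection is then hyperholomorphic \cite{Ver96}. The multiplication is a section of a polystable bundle of degree zero, hence parallel. So $\cA$ deforms along the twistor line through polystable Azumaya algebras. When the Picard group is trivial, polystability does not depend on the K\"ahler class, and we can pass to the next line.

In this way $\cEnd(F_k[g])$ deforms to an $\omega$-polystable Azumaya algebra on $M$, whose class in $H^2(M,\bZ/k^g)$ is that of $k^{g-1}b$. This class is algebraic. So the algebra is $\cEnd E$ for an $\omega$-semistable bundle $E$, and after twisting by a line bundle, $c_1(E)=k^{g-1}b$. This gives (i)--(iii).

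\textit{The choice of $\omega$.} Fix a very general real ample class $h$ on $M$, put $\omega_t=f+th$, and take $\omega=\omega_\epsilon$. Suppose that (iv) fails. Then $E$ is $\omega_t$-unstable for small $t$, so there is a least $t\in(0,\epsilon]$ for which $E$ is $\omega_t$-semistable. Only finitely many classes $\xi_N$ satisfy $q(\xi_N,\omega_{t/2})>0$ \cite{GKP}. Hence some $\xi=\xi_N$ has $q(\xi,\omega_t)=0$ and $q(\xi,f)\ge1$.

Bogomolov's inequality for $N$ and $E/N$ bounds $-\int\xi^2\omega_t^{2g-2}$ by $k^{2g}\int\Delta(E)\omega_t^{2g-2}$. By (ii) and the Fujiki relations, this gives $-q(\xi)\le a$ with $a$ depending only on $k$ and $g$. The Cauchy--Schwarz inequality in the negative definite space $\omega_t^\perp\subset\NS(M)_{\mathbb R}$ now yields
\[
1\le q(\xi,f)^2\le a\,\frac{q(f,\omega_t)^2}{q(\omega_t)}\le\frac{a\,\epsilon\,q(f,h)}2.
\]
This is impossible if $\epsilon$ was chosen small enough.
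\end{proof}

\begin{lem}\label{lem:binom}
Let $E_k$ be bundles as in Proposition~\ref{prop:E}, for $k$ in an infinite set. After passing to an infinite subset, for every pair $k,l$ there are $u,c\in\bQ$ with
\[
\chi(E_k,E_l\otimes\pi^*\cO(j))=\binom{uj+c}{g}\qquad\text{for all }j\in\bZ.
\]
\end{lem}

\begin{proof}
For a line bundle $N$ on $S_0$, we have $(F_l\otimes N)[g]=F_l[g]\otimes N[g]$. Hence
\begin{equation}\label{eq:sym}
\Ext^*(F_k[g],F_l[g]\otimes N[g])\cong\on{Sym}^g\Ext^*(F_k,F_l\otimes N).
\end{equation}
In particular the traceless part of $\Ext^2(F_k[g],F_k[g])$ vanishes. So $\bP(F_k[g])$ deforms with $Y$, and $\kappa_k=\kappa(F_k[g])$ lies in the subring $I\subset H^*(Y,\bQ)$ of classes which remain Hodge on all small deformations.

A finite index subgroup of the monodromy group acts on $H^*(Y,\bQ)$ through $\on{Spin}(H^2,q)$ \cite{Ver13}, and so fixes $I$. After passing to an infinite subset, we may therefore assume that the parallel transports in (iii) all agree on $I$.

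By Fujiki's theorem \cite{Fuj}, there is a polynomial $R$ with
\[
\int_Y\kappa_k^\vee\,\kappa_l\,\on{td}(Y)\,e^\lambda=R(q(\lambda))\qquad\text{for all }\lambda\in H^2(Y,\bQ).
\]
The Euler characteristic of \eqref{eq:sym} is $R(q(\lambda))$, where $\lambda$ is the difference of the classes $c_1/\rk$ of the two bundles. It also equals $\binom{x+g-1}{g}$ for $x=\chi(F_k,F_l\otimes N)$. By Riemann--Roch on $S_0$, as $N$ varies, $x$ is an affine function of $q(\lambda)$, which takes infinitely many values. So $R$ is the binomial coefficient $\binom{\cdot}{g}$ of an affine function. The same $R$ computes $\chi(E_k,E_l\otimes\pi^*\cO(j))$, and $q(\lambda+jf)$ is affine in $j$ because $q(f)=0$.
\end{proof}

\section{The Poincar\'e sheaf}

\subsection{Main results}\label{sec:main}
We keep the notation of \S\ref{sec:BM} and \S\ref{sec:Ari}.

\begin{thm}\label{thm:main}
Let $\beta$ be a very ample class on a K3 surface, and let $D,D'$ be generic parameters. Then $\oP$ is flat over $\cM$ and over $\cM'$, and its integral functor is a $B$-linear equivalence
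\[
\Phi\colon\Db(M',\alpha'^{-e})\isoto\Db(M,\alpha^{e'}).
\]
\end{thm}

We record two consequences before turning to the proof. The first is a categorical form of $\chi$-independence, relative to the base.

\begin{cor}
If $\chi$ and $\chi'$ are prime to $\gcd\{\beta\cdot\gamma\mid\gamma\in\Pic(S)\}$, then there is a $B$-linear equivalence $\Db(M')\simeq\Db(M)$ which sends every skyscraper sheaf to a sheaf on a fibre of $\pi$.
\end{cor}

\begin{proof}
The line bundles $\dR(G\otimes\gamma)$ have weights $\chi+\beta\cdot\gamma$. These generate $\bZ$, so $\alpha$ is trivial, and likewise $\alpha'$. The last assertion is flatness over $M'$.
\end{proof}

\begin{cor}
For every curve $C\in|\beta|$, reduced or not, the scheme-theoretic fibres satisfy $\Db(M'_C)\simeq\Db(M_C)$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:norm} below and the discussion following it, we may assume that the twists are trivial. Since $\pi$ and $\pi'$ are flat, an equivalence with kernel on $M\times_BM'$ restricts to every fibre \cite{HLS}.
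\end{proof}

\begin{rmk}
Toda's conjecture also covers non-primitive Mukai vectors, classes $\beta$ that are not very ample, and the limit category of the stack of all pure sheaves. We do not treat these here.
\end{rmk}

\subsection{Transforms of ample line bundles}\label{sec:W}
Flatness is \'etale local on $B$. So is the property of being an equivalence, as it says that the unit and counit are isomorphisms of kernels. This allows us to change the parameters.

\begin{lem}\label{lem:norm}
\'Etale locally on $B$, and up to line bundles pulled back from the two factors, the triple $(\cM,\cM',\oP)$ is isomorphic to the triple of a pair of generic parameters for which
\begin{equation}\label{eq:norm}
e\text{ and }\chi'\text{ are prime to }2g-2.
\end{equation}
\end{lem}

\begin{proof}
As $H^2(S,\bZ)$ is unimodular, it contains a class $c$ with $c\cdot\beta=r$. Let $\bar c$ be its orthogonal projection to $\NS(S)_\bQ$. Then $D+j\bar c$ is generic for every $j\in\bZ$.

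Given $C\in B$, choose a line bundle of degree $c\cdot C_i$ on each reduced component $C_i$, and extend it to a family $y$ over an \'etale neighbourhood. After shrinking the neighbourhood, $y$ has degree $c\cdot\Gamma$ on every subcurve $\Gamma$ of every fibre. Tensoring with $y^j$ then identifies $D$-stable sheaves with $(D+j\bar c)$-stable sheaves. By \eqref{eq:mult}, it changes $\oP$ by a line bundle from $\cM'$.

So $e$ and $\chi'$ can be moved freely within their classes modulo $r$. Both are prime to $r$, since $r$ divides $g-1$. Hence we can achieve \eqref{eq:norm}.
\end{proof}

From now on we assume \eqref{eq:norm}. On $\cM'$, the line bundle $\dR(F)^{-1}$ has weight $-\chi'$ and class $\theta$ on the smooth fibres. The line bundle $\dR(F\otimes\beta)\otimes\dR(F)^{-1}$ has weight $2g-2$ and class zero. Combining them gives a line bundle $L$ of weight $-e$ and class $k_0\theta$, with $k_0>0$ prime to $2g-2$.

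They also give a line bundle of weight zero and class $(2g-2)\theta$. Multiplying it by the $k_0$-th power of a sufficiently ample line bundle, we obtain an ample $H$ on $M'$ of class $k_1\theta$ with $\gcd(k_0,k_1)=1$. For $k=k_0+mk_1$, put
\[
L_k=L\otimes H^m,\qquad W_k=\pr_{1,*}(\cP\otimes L_k).
\]
By Dirichlet's theorem, infinitely many such $k$ are prime. \textit{We only consider sufficiently large primes $k$ of this form.} Then $W_k$ is a vector bundle of rank $k^g$ and weight $e'$ on $\cM^\circ$, by Theorem~\ref{thm:Ari} and Serre vanishing.

The stack $\cM$ carries line bundles of weights $2g-2$ and $e'k^g$, the latter being the extension of $\det W_k$. So it carries one of weight $e'$. We use it, together with $L$, to remove all twists. Thus $\Phi$ is a functor $\Db(M')\to\Db(M)$, and $W_k$ is a bundle on $M^\circ$ with $c_1/\rk\in-\theta/k+\bZ\theta$ on the smooth fibres.

\begin{lem}\label{lem:det}
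The Jacobian $J_K$ of $C_K$ has no nonzero $K$-rational $k$-torsion. Moreover, $c_1(W_k)\in k^{g-1}b+\bZ f$ for some $b\in\NS(M)$ with $q(b,f)\equiv-1\bmod k$.
\end{lem}

\begin{proof}
Both $C_K$ and $M_K$ have zero-cycles of degree $2g-2$. So $2g-2$ times any Galois-invariant divisor class on either of them is represented by a line bundle over $K$. The first claim follows, as $\Pic(C_K)=\Pic(S)$ is torsion-free.

Let $K'$ be the function field of $C_K$; note that $K$ is algebraically closed in $K'$. Over $K'$ the curve has a point. So both generic fibres are identified with $J_{K'}$, there is a theta bundle $\Theta$, and $W_k$ is a line bundle twist of $\widehat{L_k}$.

Since $k$ is odd, the theorem of the cube shows that $[\pm k]^*\Theta\otimes\Theta^{-k^2}$ is the $k$-th power of an element of $\Pic^0(J_{K'})$. Therefore there is a line bundle $N$ on $J_{K'}$ with $\phi_{L_k}^*N\cong L_k^{-k}$. By \S\ref{sec:semi}(a), the line bundles $\det\widehat{L_k}$ and $N^{k^{g-1}}$ differ by a $k$-torsion point. Such a point is algebraic over $K$, hence $K$-rational, hence zero.

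So $\det W_k$ has a $k^{g-1}$-th root over $K'$. The class of this root is algebraic over $K$, hence Galois-invariant. Its multiples by the coprime integers $2g-2$ and $k^{g-1}$ lie in $\Pic(M_K)=\Pic(M)/\bZ f$, so it lies there too. Any lift $b$ restricts to a class in $(-1+k\bZ)\theta$ on the smooth fibres.
\end{proof}

Applying Proposition~\ref{prop:E} to this class $b$, we obtain a vector bundle $E_k$ on $M$. In Proposition~\ref{prop:main} we will show that $E_k|_{M^\circ}$ is isomorphic to $W_k$, after a twist by a power of $\pi^*\cO(1)$.

\subsection{Extension over the linear system}\label{sec:ext}
We need one dimension estimate, proved by Arinkin's method \cite{Ari}. For $F\in M'$, let $\oP_F$ be the restriction of $\oP$, viewed as a sheaf on $M$.

\begin{lem}\label{lem:supp}
Suppose $\oP$ is flat over $M'$. Then the closed subset
\[
Z=\{(F_1,F_2)\mid\Ext^*_M(\oP_{F_1},\oP_{F_2})\ne0\}\subset M'\times_BM'
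\]
has dimension at most $2g$.
\end{lem}

\begin{proof}
Fix $C=\sum m_iC_i$. Let $A$ be the product of the Jacobians of the normalizations $\widetilde C_i$, and put $a=\dim A$. The connected group $J=\Pic^0(C)$ has dimension $g$, is an extension of $A$ by an affine group, and acts on $M_C$ and $M'_C$.

Suppose $(F_1,F_2)\in Z$ lies over $C$. As $M_C\subset M$ is a complete intersection with trivial normal bundle, some $V=\Ext^i_{M_C}(\oP_{F_1},\oP_{F_2})$ is nonzero. Translating by the universal element of $J$ and using \eqref{eq:mult}, we get
\[
V\otimes\cO_J\cong V\otimes\cP(-,F_2)\otimes\cP(-,F_1)^{-1}.
\]
Taking determinants shows that $\cP(-,F_2)\otimes\cP(-,F_1)^{-1}$ is torsion in $\Pic(J)$.

Replace $F_2$ by $F_2\otimes z$ with $z\in J$. Filtering $F_2$ by sheaves on the $C_i$, we see that this line bundle is multiplied by the pullback of the element
\[
(z^{m_i}|_{\widetilde C_i})_i\in A\cong\Pic^0(A).
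\]
The kernel of $\Pic(A)\to\Pic(J)$ is finitely generated. Hence, for any $F_1,F_2\in M'_C$, the closed set of those $z$ with $(F_1,F_2\otimes z)\in Z$ has countable image in $A$, and so has dimension at most $g-a$.

The action map $J\times M'_C\to M'_C$ has $g$-dimensional fibres, and $\dim M'_C=g$. Counting pairs $(z,F_2)$, we find that the fibre of $Z$ over $F_1$ has dimension at most $g-a$. So the fibre of $Z$ over $C$ has dimension at most $2g-a$.

Finally, integral curves of geometric genus $g_i$ on a K3 surface move in families of dimension at most $g_i$ \cite{DS}. So the curves $C$ with a given value of $a$ form a locus of dimension at most $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first prove flatness. By the definition of $\oP$, the sheaf $\pr_{1,*}(\oP\otimes L\otimes H^m)$ is the direct image of $W_k$ from $M^\circ$. By Proposition~\ref{prop:main} and \eqref{eq:codim}, it is locally free for infinitely many $m$.

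The sheaves $\oP_G\otimes L$, for $G\in M$, have finitely many Hilbert polynomials. For $m\gg0$, the fibre of the direct image at any $G$ has dimension equal to the value at $m$ of the corresponding polynomial \cite[Lecture 8]{Mum}. So these polynomials coincide, and $\oP$ is flat over $M$. By Lemma~\ref{lem:norm}, this holds for every pair of generic parameters. Exchanging the two parameters gives flatness over $M'$.

Let $\cQ\in\Db(M'\times M')$ be the kernel of $\Phi^L\circ\Phi$, where $\Phi^L$ is the left adjoint. Let $\varepsilon\colon\cQ\to\cO_\Delta$ be the counit. We have
\[
\Hom^i(\cQ,\cO_{(F_1,F_2)})=\Ext^i_M(\oP_{F_1},\oP_{F_2}),
\]
which vanishes unless $0\le i\le2g$. So $\cQ$ is locally a complex of free modules in degrees $[-2g,0]$. Its support has codimension at least $2g$ by Lemma~\ref{lem:supp}. By the acyclicity lemma, $\cQ$ is a sheaf; compare \cite{BM}. The map $\varepsilon$ is surjective, since at $(F,F)$ it corresponds to the identity of $\oP_F\ne0$. It remains to see that $\ker\varepsilon$ has zero Hilbert polynomial.

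For large $k$, the object $\Phi(L_k)$ is a twist of $E_k$ by a power of $\pi^*\cO(1)$. Take $k\ne l$ in the infinite set given by Lemma~\ref{lem:binom}, and consider
\[
p_1(j)=\chi(\Phi L_k,\Phi L_l\otimes\pi^*\cO(j)),\qquad p_2(j)=\chi(L_k,L_l\otimes\pi'^*\cO(j)).
\]
The first polynomial has the form $\binom{uj+c}g$. So does the second, with $u=l-k\ne0$, by the Riemann--Roch formula $\chi(N)=\binom{q(N)/2+g+1}g$ on $M'$.

By Theorem~\ref{thm:Ari}, the difference $p_1-p_2$ is the Hilbert polynomial of a complex supported on $B\setminus B^\circ$. It therefore has degree at most $g-2$. But a polynomial $\binom{uj+c}g$ with $u\ne0$ is determined by its two leading coefficients: they give the spacing and the mean of its roots, which form an arithmetic progression. Hence $p_1=p_2$.

Setting $j=0$ and using Serre duality, we obtain $\chi(\ker\varepsilon\otimes(H^m\boxtimes H^{-n}))=0$ for all $m\ne n$ in an infinite set. This is a polynomial in $(m,n)$, so it vanishes identically, and $\ker\varepsilon=0$. Thus $\Phi$ is fully faithful. Since $M$ and $M'$ have the same dimension and trivial canonical bundles, it is an equivalence \cite{Bri}. Lemma~\ref{lem:norm} removes the assumption \eqref{eq:norm}.
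\end{proof}

\subsection{Nodal fibres}\label{sec:nodal}
Fix $k$ and write $W=W_k$. Let $\ell\subset B^\circ$ be a general line and $X=\pi^{-1}(\ell)$, a smooth variety of dimension $g+1$. The critical locus $\Sigma$ of $X\to\ell$ is the union of the singular loci of the nodal fibres. Near $\Sigma$, the map is $t=x_1x_2$ in local coordinates.

Let $J\to\ell$ be the relative $\Pic^0$. Translation by $y\in J$ changes $L_k$ by $\cP_y^{\pm k}$, the sign depending only on conventions. Together with \eqref{eq:mult}, pulling back sections gives isomorphisms
\[
W_G=H^0(\cP_G\otimes L_k)\isoto H^0(\cP_{G\otimes y^{\pm k}}\otimes L_k)=W_{G\otimes y^{\pm k}},
\]
defined up to scalars. As $G$ varies, they identify the translate of $W$ by $y^{\pm k}$ with a twist of $W$ by $\cP(-,y)^{\pm1}$. On a smooth fibre, $\bP(W)$ has only finitely many automorphisms over the identity, and $J$ is connected, so the cocycle condition holds. Hence $J$ acts on $\bP(W)$, covering its action on $X$ through $y\mapsto y^{\pm k}$.

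Let $M_C$ be a nodal fibre. The subgroup $\Gm\subset\Pic^0(C)$ fixes the singular locus $A$. For $G\in A$, formula \eqref{eq:PG} identifies $W_G$ with the sections of a line bundle on $\Pi'$ of class $(k-1)A'_0+k\rho'^*\theta_A$. Its direct image under $\rho'$ is a sum of $k$ line bundles of class $k\theta_A$, with consecutive $\Gm$-weights. Therefore
\begin{equation}\label{eq:weights}
W|_A=V_0\oplus\dots\oplus V_{k-1},
\end{equation}
where $V_j$ has weight $j$, up to a common shift. By \eqref{eq:mult}, and up to a common line bundle, each $V_j$ is the Fourier transform of a line bundle of class $k\theta_A$. So the $V_j$ are stable of rank $k^{g-1}$, with a common slope $\mu_A$.

\begin{lem}\label{lem:disc}
In $H^4(X,\mathbb C)$ we have $\Delta(W|_X)=\frac1{12}k^{2g-2}(k^2-1)\,c_2(M)|_X$.
\end{lem}

\begin{proof}
The action of $J$ identifies $\pi^*\on{Lie}(J)$ with the sheaf of vertical vector fields away from $\Sigma$. It does so everywhere, since both sheaves are reflexive. We get an exact sequence
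\[
0\longrightarrow\pi^*\on{Lie}(J)\longrightarrow T_X\longrightarrow\pi^*T_\ell\otimes I_\Sigma\longrightarrow0.
\]
The normal bundle of $X$ in $M$ is also pulled back from the curve $\ell$. Hence $c_2(M)|_X=[\Sigma]$.

Differentiating the action on $\bP(W)$ gives a flat holomorphic partial connection on $\cEnd W$ along the vertical vector fields. These define a foliation of codimension one on $X\setminus\Sigma$. Choose a $(1,0)$-connection which extends the partial connection outside a tubular neighbourhood of $\Sigma$. There, its curvature lies in the ideal generated by $dt$, so the form $\ch_2$ vanishes. Thus $\ch_2(\cEnd W)$ is a linear combination of the classes of the components of $\Sigma$.

Each coefficient is computed on a transverse disc by Bott's residue formula \cite{Bott,BB}, applied to the vector field $\zeta=x_1\partial_1-x_2\partial_2$. At a point of $\Sigma$, the field $\zeta$ corresponds to the standard generator of $\on{Lie}(\Gm)$, up to sign. Since $\Gm$ acts on $X$ through its $k$-th power, \eqref{eq:weights} shows that $\zeta$ acts on the fibre of $\cEnd W$ with eigenvalues $(i-j)/k$ for $0\le i,j<k$, each pair occurring $k^{2g-2}$ times. The linear part of $\zeta$ has determinant $-1$. So the coefficient is
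\[
-\frac{k^{2g-2}}2\sum_{i,j}\frac{(i-j)^2}{k^2}=-\frac{k^{2g-2}(k^2-1)}{12}.\qedhere
\]
\end{proof}

For a torsion-free sheaf $N$ on a fibre of $X$, let $\deg N$ be the coefficient of $m^{g-1}/(g-1)!$ in its Hilbert polynomial with respect to $\theta$, and put $\mu(N)=\deg N/\rk N$.

\begin{lem}\label{lem:stable}
The bundle $W$ is stable on every fibre of $X\to\ell$.
\end{lem}

\begin{proof}
For smooth fibres this is \S\ref{sec:semi}(a). We restrict to a nodal fibre $M_C$, and twist by a line bundle so that $c_1/\rk=-\theta/k$.

For $y\in\Gm$, the line bundle $\cP(-,y)$ is trivial on $\Pi$. So the action of $\Gm$ lifts to $\nu^*W$. The $k$-th roots of unity act trivially on $\Pi$, and they decompose
\[
\nu^*W=\bigoplus_{j\in\bZ/k}T_j.
\]
By \eqref{eq:weights}, the weights along $A_0$ form an interval of $k$ consecutive integers, and so do those along $A_\infty$. Hence each $T_j$ has a single weight along each section. It is therefore equivariantly isomorphic to $\rho^*V'_j\otimes\cO(d_jA_0)$, where $V'_j$ is stable of slope $\mu_A$.

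As $\nu^*W$ has slope $-1/k$ on the rulings, the two intervals differ by a shift of one. We can thus index the summands so that $d_0=-1$, all other $d_j$ vanish, and the gluing identifies $T_j|_{A_\infty}$ with $T_{j+1}|_{A_0}$.

Suppose $N\subset W$ has rank $0<n<k^g$ and $\mu(N)\ge\mu(W)$. The group $\Gm$ acts on the Quot scheme of $W$. Replacing $N$ by the saturation of its limit, we may assume it is saturated and invariant. The corresponding saturated subsheaf of $\nu^*W$ is then
\[
\widetilde N=\bigoplus_j\rho^*U_j\otimes\cO(d_jA_0),\qquad U_j\subset V'_j,\quad n_j=\rk U_j.
\]
The sheaf $N$ is the kernel of the difference of the two restriction maps $\nu_*\widetilde N\to W|_A$. The image of this difference has rank
\[
s\ge\sum_j\max(n_j,n_{j+1})\ge n+\max_jn_j-n_0.
\]
By Riemann--Roch on $\Pi$, we have $\deg N=c_1(\widetilde N)\cdot\theta^{g-1}-(s-n)(g-1)!$. Comparing with the same formula for $W$ gives
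\[
\deg N-n\mu(W)=(g-1)\sum_j(\deg U_j-n_j\mu_A)-(g-1)!\,\Big(n_0+s-n-\frac nk\Big).
\]
The first term is at most zero, and the last bracket is at least $\max_jn_j-n/k\ge0$. So both vanish. Then all $n_j$ are equal, and each $U_j$ is $0$ or $V'_j$. This contradicts $0<n<k^g$.
\end{proof}

\subsection{The transforms as hyperholomorphic bundles}\label{sec:comp}
Recall that $E_k$ is the bundle of Proposition~\ref{prop:E} attached to the class $b$ of Lemma~\ref{lem:det}.

\begin{lem}\label{lem:generic}
The bundles $E_k$ and $W_k$ are isomorphic on $M_K$.
\end{lem}

\begin{proof}
The class $c_2(M)$ vanishes on the smooth fibres. So on the geometric generic fibre, $E_k$ is semistable with $\Delta=0$, and it has the same rank and determinant as $W_k$. By \S\ref{sec:semi}(b) and (c), it is isomorphic there to $W_k\otimes P_z$, where $k^gz=0$. The point $kz$ is uniquely determined, hence $K$-rational, and so it vanishes by Lemma~\ref{lem:det}. Thus the two bundles are geometrically isomorphic. Being simple, they are isomorphic over $K$.
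\end{proof}

\begin{prop}\label{prop:main}
There is an integer $j$ with $W_k\cong E_k\otimes\pi^*\cO(j)$ on $M^\circ$.
\end{prop}

\begin{proof}
Write $E=E_k$ and $W=W_k$. We first work on $X=\pi^{-1}(\ell)$ for a general line $\ell$, where the two bundles agree on the generic fibre by Lemma~\ref{lem:generic}. Choose an ample $\bQ$-class $h$ restricting to $\theta$ on the fibres, and put $\Delta_h=\Delta\cdot h^{g-1}$. By Proposition~\ref{prop:E}(ii) and Lemma~\ref{lem:disc},
\begin{equation}\label{eq:equal}
\Delta_h(E|_X)=\Delta_h(W|_X).
\end{equation}

Apply Langton's algorithm \cite[\S 2.B]{HL} to $E|_X$. Each step replaces a reflexive sheaf $E^{(i)}$, unstable on a fibre $X_t$, by the kernel $E^{(i+1)}$ of its map to a torsion-free destabilizing quotient $Q$ on that fibre. The kernel is again reflexive. Since $X_t$ has trivial normal bundle and $K_X$ is pulled back from $\ell$, Riemann--Roch gives
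\[
\Delta_h(E^{(i+1)})-\Delta_h(E^{(i)})=2k^g\rk(Q)\big(\mu(Q)-\mu(E^{(i)}|_{X_t})\big)<0.
\]
After finitely many steps, we reach a reflexive sheaf $E^{(n)}$ which is semistable on every fibre.

The sheaf $\pi_*\cHom(W,E^{(n)})$ is a line bundle $\cO(-j)$ on $\ell$, and the evaluation map $W\otimes\pi^*\cO(-j)\to E^{(n)}$ is nonzero on every fibre. By Lemma~\ref{lem:stable}, it is injective on every fibre. So it is an isomorphism in codimension one, and hence an isomorphism. Now \eqref{eq:equal} forces $n=0$: no modification has taken place.

Finally, $\pi_*\cHom(W,E)$ is a reflexive sheaf of rank one on $B^\circ$, so it is again of the form $\cO(-j)$. The evaluation map $\varphi\colon W\otimes\pi^*\cO(-j)\to E$ vanishes identically on fibres only over a set of codimension at least two, which a general line avoids. By the above, $\varphi|_X$ is an isomorphism. The divisor of $\det\varphi$ is pulled back from $B^\circ$ and does not meet $X$, so it is empty.
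\end{proof}

\end{document}
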